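# Counting graphs with heavy-tailed degrees: a local limit theorem for degree sequences at all densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the probability that an inhomogeneous random graph has a prescribed degree sequence. The answer is the Bethe approximation times an explicit determinant. One formula covers sparse, intermediate and dense graphs, and allows vertices of degree one to coexist with hubs of almost linear degree. In particular, it counts the simple graphs with a power-law degree sequence of any exponent $\tau>2$. For the sequences produced by independent sampling, this was previously known only for $\tau>1+\sqrt3$.

## 1. Introduction

Olhede and Wolfe [OW] study the random graph with independent edges of probabilities $p_{ij}=\pi_i\pi_j$. They describe the law of a single degree. They close by asking for the joint behaviour of the degrees, and for results beyond the multiplicative model. We give the asymptotics of the full joint mass function.

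Let $\lambda_{ij}=p_{ij}/(1-p_{ij})$, with $\lambda_{ii}=0$. The degree vector $D$ satisfies
$$\mathbb P(D=d)=Z_\lambda(d)\prod_{i<j}(1-p_{ij}),\qquad Z_\lambda(d)=\sum_{G:\ \deg G=d}\ \prod_{ij\in G}\lambda_{ij},$$
where $G$ runs over simple graphs on $[n]$. When all the weights equal 1, $Z_\lambda(d)$ is the number $N(d)$ of graphs with degrees $d$.

Vertices of degree zero can be deleted, so assume $d_i\ge1$. Let $M=\sum d_i$, assumed even, and $\Delta=\max d_i$. Let $J$ be the sum of the $\Delta$ largest degrees.

### Previous results

Asymptotic formulae for $N(d)$ are known in the following ranges.

- **Small maximum degree.** Work beginning with Bender and Canfield [BC] reached $\Delta=o(M^{1/3})$ in McKay and Wormald [MW2]. Janson [Ja] treated $\sum d_i^2=O(M)$. Burstein and Rubin [BR] gave an expansion scheme for $\Delta\le M^{1/2-c}$.
- **Nearly regular sequences**, at all densities: McKay and Wormald [MW1, MW2], and Liebenau and Wormald [LW].
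- **Comparable degrees.** Barvinok and Hartigan [BH] treated dense sequences. Isaev and McKay [IM] treated degrees of a common order at least $n^{c}$, also inside dense host graphs.
- **Heavy tails.** Call $d$ a *power-law sequence of exponent $\tau$* if $\#\{i:d_i\ge k\}=O(nk^{1-\tau})$ uniformly in $k$. Gao and Wormald [GW] treated $\tau>1+\sqrt3$. They reached $\tau>5/2$ under a stronger hypothesis that forces $\Delta=O(n^{1/\tau})$. Their general hypotheses imply $J=o(M)$ and $\Delta=o(M^{3/5})$.

For arbitrary graphical sequences, Mehrdad [Me] recently determined $N(d)$ up to a factor $\exp O(n\log n\log(2+M/n))$. That paper records exact asymptotics for irregular sequences of intermediate density as open. In the weighted case with all $d_i=1$, determinantal formulae are due to McCullagh [Mc] for permanents and to Yi [Yi] for hafnians.

### The formula

Let $e_k$ be the $k$th elementary symmetric polynomial. A *Bethe point* is a positive solution of
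$$r_{ij}=\frac{e_{d_i-1}(\lambda_{ik}r_{ki}:k\ne i,j)}{e_{d_i}(\lambda_{ik}r_{ki}:k\ne i,j)}\qquad(i\ne j).\tag{1}$$
Its value is
$$B=\frac{\prod_i e_{d_i}(\lambda_{ik}r_{ki}:k\ne i)}{\prod_{i<j}(1+\lambda_{ij}r_{ij}r_{ji})}.$$
The *rescaling* $\lambda_{ij}\mapsto x_ix_j\lambda_{ij}$, $r_{ij}\mapsto r_{ij}/x_i$ preserves (1). It multiplies both $Z_\lambda(d)$ and $B$ by $\prod x_i^{d_i}$.

Given edge probabilities $p$, put
$$v_{ij}=p_{ij}(1-p_{ij}),\quad V_i=\sum_jv_{ij},\quad W=\sum_iV_i,\quad m_i=\frac{V_i}W,\quad R(p)_{ij}=\frac{v_{ij}}{\sqrt{V_iV_j}}.$$
Then $I+R$ is the correlation matrix of the degrees, and $R$ has the eigenvalue 1. Define
$$\mathcal D(R)=\det(I+R)^{-1/2}\exp\left(\tfrac12\operatorname{tr}R-\tfrac14\operatorname{tr}R^2\right).$$

**Theorem 1.** *Fix $c>0$ and $K\ge1$. Let $\lambda_{ij}=\kappa_{ij}x_ix_j$ for $i\neq j$, where the $x_i>0$ are arbitrary and $\kappa_{ij}=\kappa_{ji}\in[1/K,K]$. Suppose that*
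$$\Delta=o(M),\qquad J\le(\tfrac12-c)M.$$
*Then, for large $M/\Delta$, there is a unique Bethe point, and*
$$Z_\lambda(d)=(2+o(1))\,\mathcal D(R(p^*))\,B,\qquad p^*_{ij}=\frac{\lambda_{ij}r_{ij}r_{ji}}{1+\lambda_{ij}r_{ij}r_{ji}}.$$

The constant $\frac12$ is optimal. Take $k$ vertices of degree $\Delta$ and $k\Delta-k^2$ of degree one, where $k$ is even, $k\to\infty$ and $k=o(\Delta)$. Then $J/M\to\frac12$, but no graph has these degrees. The same threshold appears in the stability condition of Gao and Greenhill [GG].

**Corollary 2.** *If $J=o(M)$, then $N(d)\sim\sqrt2\,e^{1/4}B$. This holds for every power-law sequence of exponent $\tau>2$, and more generally whenever the empirical degree distributions are uniformly integrable.*

**Corollary 3.** *Let $\pi\in(0,1]^n$. Suppose that $p_{ij}/(\pi_i\pi_j)\in[1/K,K]$ and $p_{ij}\le1-1/K$ for $i\neq j$, and that*
$$\|\pi\|_1\to\infty,\qquad \|\pi\|_\infty\|\pi\|_2^2=o(\|\pi\|_1).$$
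*Then Theorem 1 gives $\mathbb P(D=d)$ within a factor $1+o(1)$, uniformly on a set of sequences of total probability $1-o(1)$.*

This covers the model $\pi_i=\theta_ni^{-\gamma}$ of [OW] for every $\gamma\in(0,1)$, whenever the expected number of edges diverges. It also covers degree-corrected block models with these weights. Moreover, given $D=d$, the graph has law $\prod_{ij\in G}\kappa_{ij}/Z_\kappa(d)$, which is free of the degree parameters $x$. Theorem 1 evaluates this conditional likelihood within a factor $1+o(1)$.

These results follow from a general local limit theorem, which also allows zero weights.

**Theorem 4.** *Fix $K\ge1\ge\gamma>0$, and let $\varepsilon\to0$. Suppose that all $V_i>0$ and that:*

- **(A1)** $|\sum_jp_{ij}-d_i|\le\varepsilon V_i$ *and* $m_i\le\varepsilon$ *for every $i$;*
- **(A2)** *every $i$ has $V_i\ge1/\varepsilon$ or $\max_jp_{ij}\le\varepsilon$;*
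- **(A3)** $v_{ij}\le KV_iV_j/W$ *for all $i,j$;*
- **(A4)** *all but one of the eigenvalues of $R=R(p)$ have modulus at most $1-\gamma$.*

*Then there is a Bethe point with all $r_{ij}=1+O(\varepsilon)$, and for any such point*
$$Z_\lambda(d)=(2+o(1))\,\mathcal D(R)\,B.$$

For example, take the $d$-regular sequence with $p=d/(n-1)\le\frac12$. Rescaling to unit weights gives $r_{ij}^2=d/(n-1-d)$, and so
$$N\sim\sqrt2e^{1/4}\binom{n-1}d^n\left(p^p(1-p)^{1-p}\right)^{\binom n2}.$$
This is the formula proved in three separate ranges in [MW1, MW2, LW].

As in [BH, IM], the general formula involves the solution of a system of equations. Section 8 gives a convergent iteration for it. We do not obtain error rates, and in its own range [IM] is far more precise. Bipartite hosts are excluded by (A4).

### Method

We write $Z_\lambda(d)/B$ as the value at $t=1$ of a polynomial $\mathcal Z(t)$. This polynomial is the loop series of Chertkov and Chernyak [CC]; see [Vo, WF] for related uses of Bethe approximations and determinants. Its low-order coefficients are easy to find. The difficulty is to bound it.

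We linearise the large eigenvalues of $R$ by a Gaussian (Hubbard–Stratonovich) integral and remove a second saddle point by symmetry. We control the rest by replacing complex measures with probability measures on complex variables, an idea known in physics [We]. Montel's theorem then identifies the limit.

### Conventions and standard facts

Sections 2–7 prove Theorem 4. There, $C$ and the constants in $O(\cdot)$ depend only on $K$ and $\gamma$. The parameter $\varepsilon$ is sufficiently small, and $o(1)$ is uniform over vertices. Dot products are bilinear, and $|w|$ is the Euclidean norm. We use four standard facts.

- **(F1)** A sum of independent Bernoulli variables has a log-concave mass function, and each mode is within 1 of the mean [Da].
- **(F2)** Let $X_i$ be independent, centred and real, and let $k\ge1$. If their subgaussian norms are at most $A$, then $\|\sum c_iX_i\|_k\le CA\sqrt k\,|c|$. If their subexponential norms are at most $A$, then $\|\sum c_iX_i\|_k\le CA(\sqrt k\,|c|+k\max|c_i|)$ [Ve, Ch. 2].
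- **(F3)** In the subgaussian case, let $Q$ be real symmetric with $A^2\|Q\|$ below a small absolute constant. Then $\mathbb Ee^{X^TQX}$ is bounded in terms of $A$, $\|Q\|_{HS}$ and $\sum|Q_{ii}|$. This follows by integrating the Hanson–Wright inequality [RV].
- **(F4)** $\sum_{k\ge0}(ak+b)^k/k!\le3e^{2b}$ for $0\le a\le1/(4e)$ and $b\ge0$. Indeed, $(ak+b)^k\le(2ak)^k+(2b)^k$.

Call $i$ *large* if $V_i\ge1/\varepsilon$, and *small* otherwise. A small vertex has all $p_{ij}\le\varepsilon$ and $d_i=V_i(1+O(\varepsilon))$. Hence all $V_i\ge\frac12$, so $n\le2W$. There are at most $\varepsilon W$ large vertices.

Put $b_i=\sqrt{m_i}$. Then $|b|=1$, $Rb=b$, $0\le R_{ij}\le Kb_ib_j$ and $\|R\|_{HS}\le K$.

## 2. The Bethe point and the loop series

Use (1) with $j=i$ to define $c_i=r_{ii}$.

**Lemma 5.** *There is a Bethe point with $r_{ij}=1+O(\varepsilon)$. Any such point has $c_i=1+O(\varepsilon)$.*

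*Proof.* For a real array $x$, let $\Phi(x)_{ij}$ be the logarithm of the right side of (1) at $r=e^x$. Put $\Pi_{ik}=v_{ik}/V_i$ and $(Gx)_{ij}=\sum_k\Pi_{ik}x_{ki}$. We claim that
$$\Phi(x)=-Gx+O(\varepsilon)\qquad\text{when }\|x\|_\infty\le\sqrt\varepsilon.\tag{2}$$
Fix $i,j$, and write $a_k=\lambda_{ik}e^{x_{ki}}$ for $k\ne i,j$.

If $i$ is small, then $a_k=O(\varepsilon)$ and $\sum a_k=V_i(1+(Gx)_{ij}+O(\varepsilon))$. So (2) follows from
$$d_ie_{d_i}(a)=\sum_{|S|=d_i-1}\Big(\prod_{k\in S}a_k\Big)\sum_{k\notin S}a_k=e_{d_i-1}(a)\Big(\sum_k a_k+O(\varepsilon d_i)\Big).$$

If $i$ is large, consider the Bernoulli sum with odds $a_ke^h$. For $|h|\le2\sqrt\varepsilon$, its mean is $d_i+V_i(h+(Gx)_{ij}+O(\varepsilon))$. Since $\varepsilon V_i\ge1$, the mean exceeds $d_i+1$ at $h=-(Gx)_{ij}+C\varepsilon$, and it is below $d_i-1$ at $h=-(Gx)_{ij}-C\varepsilon$. At $h=\Phi(x)_{ij}$ the values $d_i-1$ and $d_i$ are equally likely, so both are modes. Now (F1) and monotonicity of the mean give (2). In both cases more than $d_i$ of the $a_k$ are positive, so $\Phi$ is well defined.

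The matrix $\Pi$ is self-adjoint on $L^2(m)$ and similar to $R$. By (A3), $\|\Pi f\|_\infty\le K\|f\|_{L^2(m)}$. Therefore $(I+\Pi)^{-1}=I-\Pi(I+\Pi)^{-1}$ has $\ell^\infty$ operator norm at most $1+K/\gamma$.

Since $(Gx)_{ij}$ depends only on $i$, we have $(I+G)^{-1}=I-(I+\Pi)^{-1}G$, which is also bounded. By (2), the map $x\mapsto(I+G)^{-1}(\Phi(x)+Gx)$ sends the ball of radius $\sqrt\varepsilon$ into the ball of radius $C\varepsilon$. Brouwer's theorem gives a solution of $\Phi(x)=x$. The last assertion of the lemma is (2) with $j=i$. ∎

Fix such a Bethe point. For complex variables $\zeta_i$, put
$$a_{ij}=\lambda_{ij}r_{ji},\quad q_{ij}=\frac{a_{ij}c_i}{1+a_{ij}c_i},\quad z_i=c_i\zeta_i,\quad u_i=\zeta_i-1,\quad y_i=\sqrt{V_i}\,u_i,$$
$$\varphi_i=\prod_j(1+q_{ij}u_i),\qquad Y_{ij}=\sqrt{V_i}\,(1+\lambda_{ij})\frac{z_i-r_{ij}}{1+a_{ij}z_i}.$$
Whenever $\varphi_if$ is entire, define
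$$L_if=\frac{[\zeta_i^{d_i}]\,\varphi_if}{[\zeta_i^{d_i}]\,\varphi_i},\qquad L=\bigotimes_iL_i.$$
Equation (1), for $j=i$ and for $j\neq i$, says exactly that
$$L_iy_i=0,\qquad L_iY_{ij}=0.\tag{3}$$
Direct multiplication gives
$$(1+\lambda_{ij}r_{ij}r_{ji})(1+\lambda_{ij}z_iz_j)=(1+a_{ij}z_i)(1+a_{ji}z_j)(1+R_{ij}Y_{ij}Y_{ji}).\tag{4}$$
Since $Z_\lambda(d)=[z^d]\prod_{i<j}(1+\lambda_{ij}z_iz_j)$, it follows that
$$Z_\lambda(d)=B\,\mathcal Z(1),\qquad \mathcal Z(t)=L\prod_{i<j}(1+tR_{ij}Y_{ij}Y_{ji}).\tag{5}$$

## 3. Estimates at one vertex

In this section and the next, fix $i$ and drop it from the notation. Let $\zeta=e^{\mathrm i\vartheta}$ with $|\vartheta|\le\pi$. Then $\operatorname{Re}u=-|u|^2/2$, $|y|\asymp\sqrt V|\vartheta|$ and $|y|\le2\sqrt V$.

We have $q_j=p_j+O(\varepsilon v_j)$. The polynomial $\varphi$ is the generating function of a Bernoulli sum with variance $V(1+O(\varepsilon))$. By (3), $d$ is a mode of this sum. So (F1) and Chebyshev's inequality give
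$$\Big|\sum_j q_j-d\Big|\le1,\qquad P:=[\zeta^d]\varphi\ge\frac1{C\sqrt V}.$$

Put $\beta_j=\exp(-q_j(1-q_j)|u|^2/2)$. Since $|1+q_ju|^2=1-q_j(1-q_j)|u|^2$,
$$|1+q_ju|\le\beta_j,\qquad e^{-1/2}\le\beta_j\le1,\qquad\prod_j\beta_j\le e^{-(1-C\varepsilon)|y|^2/2}.$$

Set $\eta=\gamma/200$. For $w\in\mathbb C$, define
$$\Gamma(w)=\max_{|\zeta|=1}\big(\operatorname{Re}(wy)-|y|^2/2\big)=\sqrt V\,|\sqrt V+w|-V-\sqrt V\operatorname{Re}w,$$
$$H(w)=e^{\Gamma(w)+\eta|w|^2},\qquad \mathfrak m_k(w)=\int(1+|y|)^k|e^{wy}|\prod_j\beta_j\,\frac{d\vartheta}{2\pi P}.$$
Note that $0\le\Gamma(w)\le|w|^2/2$.

A *function in slot $j$* is a function $f=h/(1+q_ju)$ with $h$ entire. Put
$$\|f\|_{(k)}=\max_{|\zeta|=1}\frac{|h|}{(1+|y|)^k}.$$
Then $\|f\|_{(1)}\le C\sqrt V\|f\|_{(2)}$. For functions in distinct slots, Cauchy's formula gives
$$|L(e^{wy}f_1\cdots f_l)|\le e^{l/2}\,\mathfrak m_{k_1+\dots+k_l}(w)\prod_a\|f_a\|_{(k_a)}.\tag{6}$$

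**Lemma 6.**

(a) $\mathfrak m_k(w)\le C\big(C(\sqrt k+|w|)\big)^kH(w)$ *for all $k\geq0$.*

(b) $|Le^{wy}|\le H(w)$, *and* $Ly^2=-1+o(1)$.

(c) *We have*
$$Y_j=\ell_j\sqrt V\,\frac{u-\tau_j}{1+q_ju}=\ell_jy+Q_j,$$
*where $\ell_j=1+O(\varepsilon)$, $\tau_j=O(\varepsilon)$, $LQ_j=0$ and $\|Q_j\|_{(2)}\le Cp_j/\sqrt V$. In particular, $\|Y_j\|_{(1)}\le C$.*

The absence of a constant factor in (b) matters, because that bound will be multiplied over all vertices.

*Proof.* (a) The arc $|y|\le8|w|$ has $d\vartheta/P$-measure at most $C|w|$. On it, $|e^{wy}|\prod\beta_j\le e^{\Gamma(w)+C\varepsilon|w|^2}$. Off it, the same product is at most $e^{-|y|^2/4}$. Hence
$$\mathfrak m_k(w)\le C(1+|w|)\big(C(\sqrt k+|w|)\big)^ke^{\Gamma(w)+\eta|w|^2/2},\tag{7}$$
which implies (a).

(b) For $|w|$ larger than a constant $w_0\geq1$, the inequality follows from (7) with $k=0$. For $|w|\le w_0$, we show that $Le^{wy}=F(w)+o(1)$ uniformly, where $F$ is entire and
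$$F(0)=1,\quad F'(0)=0,\quad F''(0)=-1+o(1),\quad|F(w)|\le e^{\Gamma(w)+o(1)|w|^2}.$$

*Large vertices.* Substitute $\vartheta=x/\sqrt V$. Locally uniformly in $x$, we have $y\to\mathrm ix$ and, by the central limit theorem, $\varphi\zeta^{-d}\to e^{-x^2/2}$. The bound on $\prod\beta_j$ gives dominated convergence, so we can take $F(w)=e^{-w^2/2}$. The bound on $|F|$ holds because $\Gamma(w)=(\operatorname{Im}w)^2/2+O(|w|^3/\sqrt V)$.

*Small vertices.* Since $\operatorname{Re}u\le0$ and $V\le1/\varepsilon$,
$$|\varphi-e^{du}|\le\tfrac12\sum q_j^2|u|^2+\Big|\sum q_j-d\Big||u|\le C\varepsilon|y|^2+C\sqrt\varepsilon|y|.$$
Both $|\varphi|$ and $|e^{du}|$ are at most $e^{-|y|^2/4}$. Replacing $\varphi$ by $e^{du}$ therefore changes $Le^{wy}$ by $o(1)$, and it gives $F(w)=e^{-w\sqrt V}(1+w\sqrt V/d)^d$. Using $\log x\le x-1$,
$$\log|F(w)|\le\max_{|\zeta|=1}\big(\operatorname{Re}(wy)-d|u|^2/2\big)\le\Gamma(w)+C\varepsilon|w|^2.$$
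The last step holds because the maximum is attained where $|y|\le3|w|$.

In both cases, (3) shows that $Le^{wy}-F(w)$ has a double zero at 0. By the Schwarz lemma it is $o(1)|w|^2$. Both claims follow.

(c) The first formula holds with $\ell_j=c(1+\lambda_j)/(1+a_jc)$ and $\tau_j=r_j/c-1$. Thus
$$Q_j=-\ell_j\sqrt V\,\frac{q_ju^2+\tau_j}{1+q_ju}.$$
The identities $L1=1$ and $Lu=LY_j=0$ give
$$\frac{\tau_j}{1+q_j\tau_j}=L\frac u{1+q_ju}=-q_jL\frac{u^2}{1+q_ju}.$$
By (6), the right side is $O(p_j/V)$. The bound on $Q_j$ follows. ∎

## 4. A probabilistic representation

A *symbol of order $k\in\{1,2\}$* is a function $f$ in some slot with $Lf=0$ and $\|f\|_{(k)}\le1$. The slot and the order are part of the data. We also use $y$ as an extra symbol of order 1 that belongs to no slot.

**Lemma 7.** *Fix $w\in\mathbb C$. On some probability space there are a variable $\sigma$ with $|\sigma|=1$, a variable $N$ with $\mathbb P(N=k)=2^{-k}$ for $k\geq1$, and uniformly bounded complex variables $\hat f$, one for each symbol, with the following properties.*

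(a) *If $k,l\ge0$ and $f_1,\dots,f_l$ lie in distinct slots, then*
$$L(e^{wy}y^kf_1\cdots f_l)=H(w)\,\mathbb E[\sigma\hat y^k\hat f_1\cdots\hat f_l].$$

(b) *Put $T=C(N+|w|^2)^{1/2}\ge1$. A symbol $f$ of order $k$ satisfies*
$$|\hat f|\le T^k,\qquad|\mathbb E\hat f|\le C|w|(1+|w|)^{k-1}.$$

*Proof.* Write $1+q_ju$ as the midpoint of two complex numbers $\nu_j(\zeta,\pm)$ of modulus $\beta_j$. On the product of the circle with $\{\pm\}^n$, with uniform signs, define the complex measure
$$d\nu=e^{wy}\zeta^{-d}\prod_j\nu_j\,\frac{d\vartheta}{2\pi P}.$$
For $f=h/(1+q_ju)$ put $f^*=h/\nu_j$, and put $y^*=y$. Averaging over the signs shows that the left side of (a) equals $\int y^kf_1^*\cdots f_l^*\,d\nu$.

Let $A=2(1+|y|)$. A symbol of order $k$ has $|f^*|\le A^k$. For $k\ge1$, put
$$M_k=H(w)^{-1}\int A^k\,d|\nu|=\frac{2^k\mathfrak m_k(w)}{H(w)},\qquad\Lambda_k=(2^{k+1}M_k)^{1/k}.$$
Lemma 6(a) gives $\Lambda_k\le C(k+|w|^2)^{1/2}$. Also $\sup_k\Lambda_k<\infty$, because $A$ is bounded.

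Now make the following random choices.

1. Choose $\sigma$ of modulus 1 with mean $L(e^{wy})/H(w)$. This is possible by Lemma 6(b).
2. Independently choose $N$, and then choose a point $\xi$ with law $A^N|\nu|/(H(w)M_N)$.
3. Let $\iota=(d\nu/d|\nu|)(\xi)$. Choose $\omega$ on the unit circle with density $1+\operatorname{Re}(\sigma\bar\iota\omega^N)$ with respect to the uniform law.

For a symbol $f$ of order $k$, set
$$\hat f=\big(\Lambda_N\omega/A(\xi)\big)^kf^*(\xi).$$
Then $|\hat f|\le\Lambda_N^k\le T^k$.

For $k\ge1$ we have $\mathbb E[\sigma\omega^k\mid\sigma,N,\xi]=\frac\iota2\mathbf 1_{N=k}$. So a monomial $F$ in the symbols, of total order $k\ge1$, satisfies
$$\mathbb E[\sigma\hat F\mid\sigma]=\frac{2^{-k-1}\Lambda_k^k}{H(w)M_k}\int F^*d\nu=\frac1{H(w)}\int F^*d\nu.$$
This proves (a); the case of total order zero is the choice of $\sigma$.

The same identity gives $|\mathbb E\hat f|\le|L(e^{wy}f)|/H(w)$. For $|w|\ge1$, (b) now follows from (6) and Lemma 6(a). For $|w|\le1$, it follows from the Schwarz lemma, since $Lf=0$. ∎

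## 5. Estimates at one edge

Let $0<\rho\le\gamma/100$, and put
$$\Omega=\{s\in\mathbb C:\operatorname{dist}(s,[0,1])<\rho\}.$$
For $s\in\Omega$ and $t=s^2$, define
$$\Psi_{ij}=(1+tR_{ij}Y_{ij}Y_{ji})\,e^{-tR_{ij}y_iy_j}.$$

A *term of type $(k,l)$ and size $\varsigma$* is a series $\sum_ac_af_a(\zeta_i)f'_a(\zeta_j)$ with $\sum|c_a|\le\varsigma$. Here $f_a$ is a symbol of order $k$ at vertex $i$ in slot $j$, and $f'_a$ is a symbol of order $l$ at vertex $j$ in slot $i$. Order 0 means the constant function 1.

**Lemma 8.**

(a) *The function $\Psi_{ij}-1$ is a sum of the following terms:*

- *a term of type $(1,1)$ and size $C\varepsilon b_ib_j$;*
- *terms of types $(0,0)$, $(2,0)$ and $(0,2)$, each of size $Cm_im_j$;*
- *only if $i$ and $j$ are both large, terms of types $(2,1)$ and $(1,2)$, of sizes $Cb_j/\sqrt W$ and $Cb_i/\sqrt W$ respectively.*

(b) *For $\alpha\in\Omega$ and $|\zeta_i|=|\zeta_j|=1$,*
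$$\big|(1+q_{ij}u_i)(1+q_{ji}u_j)(1+\alpha(\Psi_{ij}-1))\big|\le\beta_{ij}\beta_{ji}\exp\big(C\rho v_{ij}|u_iu_j|+C\varepsilon v_{ij}\big).$$

*Proof.* Drop the indices, mark objects at $j$ by a prime, and put $x=tR_{ij}$.

(a) We have
$$\Psi-1=x(YY'-yy')+\sum_{k\ge2}(-x)^k\left(\frac{(yy')^k}{k!}-\frac{YY'(yy')^{k-1}}{(k-1)!}\right).$$
By Lemma 6(c), $YY'-yy'=(\ell\ell'-1)yy'+QY'+\ell yQ'$. So $x(YY'-yy')$ consists of terms of types $(1,1)$, $(2,1)$ and $(1,2)$, with respective sizes
$$C\varepsilon b_ib_j,\qquad Cp\,b_ib_j/\sqrt V,\qquad Cp\,b_ib_j/\sqrt{V'}.\tag{8}$$

For $k\ge2$, let $f$ be $y^k$ or $Yy^{k-1}$, and write $f=f^\circ+Lf$. Both $\|f^\circ\|_{(2)}$ and $|Lf|$ are at most $C(2\sqrt V)^{k-2}$. Since $R_{ij}\sqrt{VV'}=v\le\frac14$,
$$\sum_{k\ge2}\frac{|x|^k(4\sqrt{VV'})^{k-2}}{(k-1)!}\le CR_{ij}^2.$$
So the sum over $k\geq2$ consists of terms of types $(0,0)$, $(2,0)$, $(0,2)$ and $(2,2)$, each of size $CR_{ij}^2\le Cm_im_j$. The last is also a term of type $(2,1)$ and size $CR_{ij}^2\sqrt{V'}=CR_{ij}v/\sqrt V$, which fits into (8).

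If $i$ or $j$ is small, then $p\le\varepsilon$. In that case the $(2,1)$ and $(1,2)$ terms are also $(1,1)$ terms of size $C\varepsilon b_ib_j$. If both are large, use $b_i/\sqrt{V_i}=1/\sqrt W$.

(b) Choose $t_0\in[0,1]$ within $3\rho$ of $t$. Put
$$A_0=(1+pu)(1+pu'),\qquad A_1=A_0+vuu'=1+p(\zeta\zeta'-1),$$
and
$$X=v(|u|^2+|u'|^2)-2t_0v\operatorname{Re}(uu')=(1-t_0)v(|u|^2+|u'|^2)+t_0v|\zeta\zeta'-1|^2.$$
Then $2(1-t_0)v|uu'|\le X\le2$. Hence
$$\begin{aligned}|A_0+t_0vuu'|^2&=(1-t_0)|A_0|^2+t_0|A_1|^2-t_0(1-t_0)v^2|uu'|^2\\&=1-X+(1-t_0)^2v^2|uu'|^2\le(1-X/2)^2\le e^{-X}.\end{aligned}$$
It follows that
$$\big|(A_0+t_0vuu')e^{-t_0vuu'}\big|\le e^{-v(|u|^2+|u'|^2)/2}=\beta\beta'+O(\varepsilon v).$$

By Lemma 6(c), the function $(1+qu)(1+q'u')\Psi$ differs from $(A_0+t_0vuu')e^{-t_0vuu'}$ by $O(\rho v|uu'|+\varepsilon v)$. Since $\beta\beta'\ge1/e$, this proves (b) for $\alpha=1$. The case $\alpha=0$ is clear, and convexity gives all $\alpha\in[0,1]$. Finally,
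$$(1+qu)(1+q'u')(\Psi-1)=O(v|uu'|+\varepsilon v),$$
so moving $\alpha$ by at most $\rho$ preserves the bound. ∎

## 6. The main estimate

For $0<\theta<1$, write $R=R_0+R_1$, where $R_0$ is the spectral part of $R$ with eigenvalues of modulus greater than $\theta$. Since $R$ has zero diagonal,
$$\|R_1\|\le\theta,\qquad\|R_1\|_{HS}\le K,\qquad\sum_i|(R_1)_{ii}|\le\operatorname{rank}R_0\le K^2/\theta^2.\tag{9}$$

For $w\in\mathbb C^n$, $s\in\Omega$ and $t=s^2$, consider the polynomial
$$\mathcal I(\alpha)=L\Big[e^{w\cdot y}\,e^{ty^TR_1y/2}\prod_{i<j}\big(1+\alpha(\Psi_{ij}-1)\big)\Big].$$

**Proposition 9.** *There are $\rho$ and $\theta$, depending only on $K$ and $\gamma$, such that for all $w$ and $s$,*
$$|\mathcal I(1)|\le C\exp\Big(\sum_i\Gamma_i(w_i)+3\eta|w|^2\Big).$$

*Proof.* We choose small constants $\rho$, $\delta$ and $\theta$, in that order, with $\varepsilon\le\theta\le\min(\rho,\delta)$. Within this proof, $C$ does not depend on them, while $C_\theta$ may. Put
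$$\mathcal H=e^{\eta|w|^2}\prod_iH_i(w_i).$$

We apply Lemma 7 independently at different vertices. When we expand by Lemma 8(a), each monomial uses each slot at most once. All the expansions converge uniformly, because for fixed $n$ and $w$ the hatted variables are uniformly bounded.

**Step 1: a crude bound.** We show that
$$|\mathcal I(\alpha)|\le\mathcal H\,e^{C\theta W}\qquad(\alpha\in\Omega).\tag{10}$$

At each large vertex, write $L_i$ as an integral over the circle, fix $\zeta_i$, and put $T_i=1+|y_i|$. At each small vertex, use Lemma 7.

For pairs of large vertices, use Lemma 8(b). The sum of $v_{ij}|u_iu_j|$ over these pairs is at most $\frac12\sum_{\text{large}}|y_i|^2$.

Every other pair has $q_{ij},q_{ji}\le2\varepsilon$. So a symbol of order $k$ at a large endpoint $i$ has modulus at most $2T_i^k$. By Lemma 8(a), the product over these pairs has modulus at most
$$\exp\Big(C\varepsilon\Big(\sum b_iT_i\Big)^2+C\sum m_iT_i^2\Big)\le\exp\Big(C\varepsilon\sum T_i^2\Big).$$
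The factor containing $R_1$ has modulus at most $\exp(\theta\sum T_i^2)$. Altogether,
$$|\mathcal I(\alpha)|\le e^{C\varepsilon W}\prod_{\text{small}}\Big(H_i(w_i)\,\mathbb Ee^{C\theta T_i^2}\Big)\prod_{\text{large}}\ \sum_{k\ge0}\frac{(C\rho)^k\,\mathfrak m_{2k}(w_i)}{k!}.$$

For small $\theta$, we have $\mathbb Ee^{C\theta T_i^2}\le e^{C\theta(1+|w_i|^2)}$. For small $\rho$, Lemma 6(a) and (F4) bound the factor of a large vertex by $CH_i(w_i)e^{C\rho|w_i|^2}$. There are at most $2W$ small vertices and at most $\varepsilon W$ large ones. Fixing $\rho$ with $C\rho\le\eta$ proves (10).

**Step 2: a sharp bound for the low coefficients.** Write $\mathcal I(\alpha)=\sum\mathcal I_k\alpha^k$. We show that
$$\sum_{k\le\delta W}2^k|\mathcal I_k|\le C_\theta\mathcal H\qquad\text{if }|w|^2\le\delta W.\tag{11}$$

Use Lemma 7 at every vertex. Let $U_{ij}$ be the expansion of $\Psi_{ij}-1$ in Lemma 8(a), with each symbol $f$ replaced by $\hat f$. By the Cauchy–Schwarz inequality,
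$$|\mathcal I_k|\le\prod_iH_i(w_i)\cdot\big\|e^{t\hat y^TR_1\hat y/2}\big\|_2\cdot\big\|e_k(U_{ij}:i<j)\big\|_2.\tag{12}$$

*The first norm.* Centre the variable $\hat y_i\sqrt{N_i}/(\sqrt{N_i}+|w_i|)$. By Lemma 7(b), the result has modulus at most $C\sqrt{N_i}$, and it differs from $\hat y_i$ by at most $C|w_i|$.

Let $a$ be the real or the imaginary part of $s\hat y$. Then $a=a_0+a_1$, where $|a_1|\le C|w|$ and $a_0$ has independent centred coordinates of subgaussian norm at most $C$. We have
$$\pm a^TR_1a\le a_0^T(\pm R_1+R_1^2/\theta)a_0+2\theta|a_1|^2,$$
and the matrix on the right has norm at most $2\theta$. The quantity $\operatorname{Re}(t\hat y^TR_1\hat y)$ is the difference of the two forms $a^TR_1a$. So for small $\theta$, Cauchy–Schwarz, (9) and (F3) give
$$\big\|e^{t\hat y^TR_1\hat y/2}\big\|_2\le C_\theta e^{C\theta|w|^2}.\tag{13}$$

*The second norm.* Let $\chi_i$ be new independent variables, equal to $2$ with probability $\frac13$ and to $-1$ otherwise. They are centred, and all their higher moments are at least 1. With $C$ as in Lemma 7(b), put
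$$X_i=\chi_iT_i+C|w_i|,\qquad X_i'=\chi_iT_i^2+C|w_i|(1+|w_i|).$$
All mixed moments of $X_i$ and $X'_i$ are nonnegative.

Take a product of $l$ hatted symbols of order 1 and $l'$ of order 2 at vertex $i$, some of them possibly conjugated. Its expectation has modulus at most $\mathbb EX_i^l(X_i')^{l'}$. For $l+l'=1$, this is the bound on the means in Lemma 7(b). For $l+l'\ge2$, it holds because $\mathbb EX_i^l(X_i')^{l'}\ge\mathbb ET_i^{l+2l'}$.

Now expand $\mathbb E|e_k(U)|^2$ into monomials and factor each expectation over the vertices. We get an upper bound by replacing each coefficient by its modulus and each symbol by $X_i$ or $X'_i$. After this replacement, Lemma 8(a) shows that $\sum U_{ij}$ is dominated coefficientwise by
$$S=C(\varepsilon S_1^2+S_1S_2+S_3+1),$$
where
$$S_1=\sum_i b_iX_i,\qquad S_2=\frac1{\sqrt W}\sum_{\text{large}}X'_i,\qquad S_3=\sum_i m_iX'_i.$$
Hence $e_k(U)$ is dominated coefficientwise by $S^k/k!$. Since all mixed moments are nonnegative,
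$$\|e_k(U)\|_2\le\|S\|_{2k}^k/k!.$$

Observe that $X_i=C\chi_i\sqrt{N_i}+O(|w_i|)$ and $X'_i=C\chi_iN_i+O(|w_i|+|w_i|^2)$. For $1\le k\le\delta W$ and $|w|^2\le\delta W$, (F2) gives
$$\begin{aligned}\|S_1\|_{4k}&\le C(\sqrt k+|w|),\\
\|S_2\|_{4k}&\le C\Big(\sqrt\varepsilon(\sqrt k+|w|)+\frac{k+|w|^2}{\sqrt W}\Big)\le C\sqrt\delta\,(\sqrt k+|w|),\\
\|S_3\|_{4k}&\le C\big(\sqrt\varepsilon(\sqrt k+|w|)+\varepsilon(k+|w|^2)\big).\end{aligned}$$
Thus $\|S\|_{2k}\le C+C\sqrt\delta(k+|w|^2)$. For small $\delta$, (F4) yields
$$\sum_{k\le\delta W}2^k\|e_k(U)\|_2\le Ce^{C\sqrt\delta|w|^2}.$$
Fix $\delta$ with $C\sqrt\delta\le\eta/2$, and require $C\theta\le\eta/2$. Then (12) and (13) prove (11).

**Step 3: combining the bounds.** If $|w|^2>\delta W$, then (10) proves the proposition, provided $C\theta\le\eta\delta$.

Otherwise, put $\mathcal I_{>}(\alpha)=\sum_{k>\delta W}\mathcal I_k\alpha^k$. By (10) and (11), $|\mathcal I_>|\le C_\theta\mathcal He^{C\theta W}$ on $\Omega$. Let $\psi$ map $\Omega$ conformally onto the unit disc, with $\psi(0)=0$. Since $\mathcal I_>$ vanishes to order more than $\delta W$ at 0, the Schwarz lemma gives
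$$|\mathcal I_>(1)|\le C_\theta\mathcal H\,e^{C\theta W}|\psi(1)|^{\delta W}.$$
The number $|\psi(1)|<1$ depends only on $\rho$. So we can take $\theta$ small enough that $e^{C\theta}|\psi(1)|^\delta\le1$. Together with (11), this gives $|\mathcal I(1)|\le C_\theta\mathcal H$. ∎

## 7. Proof of Theorem 4

Write $R_0=\sum_a\mu_a\phi_a\phi_a^T$, with $\phi_a$ real and orthonormal, $\mu_1=1$ and $\phi_1=b$. Let $g=(g_a)$ be a standard real Gaussian vector, and put
$$w=s\sum_a\sqrt{\mu_a}\,g_a\phi_a.$$
The square roots may be imaginary. We have $|w|\le|s||g|$ and $\mathbb Ee^{w\cdot y}=e^{ty^TR_0y/2}$.

Let $F(s,g)$ be the value of $\mathcal I(1)$ for this $w$. By (5), $\mathcal Z(s^2)=\mathbb EF(s,g)$. Define the holomorphic function
$$\mathcal Z^+(s)=\mathbb E\big[F(s,g)\,\mathbf 1\{g_1>-\sqrt W\}\big].$$

### Symmetry

Put $x_i=\sqrt{V_i}\zeta_i$, so that $y=x-\sqrt Wb$. Put $\tilde g=g+(\sqrt W,0,\dots,0)$. By (4), $F(1,g)e^{-|g|^2/2}$ is a constant multiple of
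$$[\zeta^d]\ \exp\Big(-\frac12\sum_a(\tilde g_a-\sqrt{\mu_a}\,\phi_a\cdot x)^2\Big)\prod_{i<j}(1+\lambda_{ij}c_ic_j\zeta_i\zeta_j).$$
Substitute $\zeta\mapsto-\zeta$. Since $M$ is even, this expression is even in $\tilde g$. Therefore
$$\mathcal Z(1)=2\mathcal Z^+(1).\tag{14}$$

### A uniform bound

For $\xi\in\mathbb C^n$, let
$$\Gamma_*(\xi)=|b+\xi|-1-\operatorname{Re}(b\cdot\xi)=\tfrac12|\xi|^2-\tfrac12(|b+\xi|-1)^2.$$
By Cauchy–Schwarz, $\sum\Gamma_i(w_i)\le W\,\Gamma_*(w/\sqrt W)$.

Put $h=g/\sqrt W=(h_1,h')$ and $\xi=\sum\sqrt{\mu_a}h_a\phi_a$, so that $w/\sqrt W=s\xi$. Suppose that $h_1>-1$. Then
$$1+h_1\le|b+\xi|\le1+h_1+|h'|,$$
and so $|h|^2\le2(|b+\xi|-1)^2+3|h'|^2$. By (A4), $|\xi|^2\le|h|^2-\gamma|h'|^2$. Consequently
$$\Gamma_*(\xi)\le\left(\tfrac12-\tfrac\gamma6\right)|h|^2.$$

The function $\Gamma_*$ is convex and nonnegative, and it vanishes at 0. Wherever its gradient exists, the gradient at $\xi$ has norm at most $2|\xi|$. So $\Gamma_*(s\xi)\le\Gamma_*(\xi)+3\rho|h|^2$ for $s\in\Omega$. Since $\rho\le\gamma/100$ and $\eta=\gamma/200$, Proposition 9 gives
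$$|F(s,g)|\le Ce^{(1/2-\gamma/10)|g|^2}\qquad(g_1>-\sqrt W).$$
The dimension of $g$ is bounded, by (9). Hence
$$|\mathcal Z^+(s)|\le C\qquad(s\in\Omega).\tag{15}$$

For $|s|<\rho$, the bound $\Gamma_i(w_i)\le|w_i|^2/2$ gives $|F(s,g)|\le Ce^{|g|^2/4}$ for every $g$. Also $W\ge1/(2\varepsilon)\to\infty$. Thus
$$\mathcal Z^+(s)=\mathcal Z(s^2)+o(1)\qquad\text{uniformly for }|s|<\rho.\tag{16}$$

### The coefficients

Fix $k$. By (5),
$$[t^k]\mathcal Z(t)=\sum_{G}\ \prod_{ij\in G}R_{ij}\ \prod_iL_i\Big(\prod_{j:\,ij\in G}Y_{ij}\Big),$$
where $G$ runs over the sets of $k$ edges. By (3), graphs with a vertex of degree one contribute nothing.

By (6), the copies of a fixed graph without isolated vertices contribute at most $C_k\prod_v\sum_ib_i^{\deg v}$. This is $O_k(\sqrt\varepsilon)$ if all degrees are at least 2 and some degree is at least 3.

Only disjoint unions of cycles remain. Lemma 6(c) gives $\|Q_{ij}\|_{(2)}\le C\sqrt\varepsilon$ at both large and small vertices. So Lemma 6(b) gives $L_i(Y_{ij}Y_{il})=-1+o(1)$ for $j\ne l$. Allowing repeated vertex labels changes the sum by $O_k(\sum m_i^2)=o(1)$. A graph with $n_l$ cycles of each length $l$ has $\prod(2l)^{n_l}n_l!$ automorphisms. Therefore
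$$[t^k]\mathcal Z(t)=[t^k]\exp\Big(\sum_{l\ge3}\frac{(-t)^l\operatorname{tr}R^l}{2l}\Big)+o(1)=[t^k]\mathcal D(tR)+o(1).\tag{17}$$

### Conclusion

For $s\in\Omega$, each eigenvalue $\mu$ of $R$ satisfies $\operatorname{Re}(1+s^2\mu)\ge\gamma/2$, and it contributes $O(\mu^2)$ to $\log\mathcal D(s^2R)$. So this logarithm is holomorphic and bounded on $\Omega$.

By (15), the functions $\mathcal Z^+(s)-\mathcal D(s^2R)$ are uniformly bounded on the fixed domain $\Omega$. By (16) and (17), each of their Taylor coefficients at 0 tends to zero. By Montel's theorem and the identity theorem, they tend to zero at $s=1$. Since $\mathcal D(R)$ is bounded away from zero, (5) and (14) prove Theorem 4. ∎

## 8. Proofs of Theorem 1 and the corollaries

Implied constants now depend on $c$ and $K$.

### Proof of Theorem 1

By rescaling, we may choose the vector $x$ freely.

*Choice of $x$.* We first find $x$ such that $\sum_jp_{ij}=d_i$ for all $i$. It suffices to minimise
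$$\sum_{i<j}\log(1+\kappa_{ij}e^{h_i+h_j})-d\cdot h$$
and to put $x=e^h$. A minimum exists if $f(h)=\sum_{i<j}(h_i+h_j)_+-d\cdot h$ is positive for all $h\ne0$.

Let $S_a=\{i:h_i>a\}$ and $T_a=\{i:h_i<-a\}$, and write $d(S)=\sum_{i\in S}d_i$. Then
$$f(h)=\int_0^\infty f(\mathbf 1_{S_a}-\mathbf 1_{T_a})\,da,\qquad f(\mathbf 1_S-\mathbf 1_T)=|S|(n-1-|T|)-d(S)+d(T).$$
Let $S$ and $T$ be disjoint and not both empty. The last expression is clearly positive if $n-1-|T|>\Delta$. Otherwise the complement of $T$ has at most $\Delta+1$ vertices, so its total degree is at most $J+\Delta<M/2$. Then $d(S)<d(T)$, and the expression is again positive.

*Size of $x$.* Let $x_*=\max x_i$. For a large constant $A$, let $U=\{j:x_*x_j\le A\}$. The vertex attaining $x_*$ has expected degree at most $\Delta$, so $|U^c|\le(1+K/A)\Delta+1$. Hence
$$d(U^c)\le(1+K/A)J+\Delta\le(1-c)M/2.$$
It follows that
$$K\Big(\sum_{j\in U}x_j\Big)^2\ge\sum_{i,j\in U}p_{ij}\ge d(U)-d(U^c)\ge cM.$$

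For $j\in U$ we have $x_j\le\sqrt A$, and $v_{ij}\gtrsim x_ix_j$ for all $i\ne j$. Therefore $V_i\gtrsim x_i\sqrt M$ for every $i$. Summing over $i$ gives $\sum x_i\lesssim\sqrt M$. Since $V_i\le d_i\le Kx_i\sum_j x_j$, we conclude that
$$V_i\asymp d_i\asymp x_i\sqrt M.\tag{18}$$

*The hypotheses of Theorem 4.* By (18), $p_{ij}\lesssim V_im_j$ and $m_j\lesssim\Delta/M$. So (A1)–(A3) hold with $\varepsilon$ a constant multiple of $\sqrt{\Delta/M}$.

The stochastic matrix $\Pi_{ij}=v_{ij}/V_i$ satisfies $\Pi_{ij}\gtrsim m_j$ for $j\in U\setminus\{i\}$, and $\sum_{j\in U}m_j\gtrsim1$. So any two of its rows have total variation distance at most $1-\gamma$, for some constant $\gamma>0$. Thus $\Pi$ contracts oscillations by the factor $1-\gamma$, which gives (A4).

Theorem 4 now gives the formula with $R(p)$ in place of $R(p^*)$. These two matrices differ by $O(\varepsilon)$ in Hilbert–Schmidt norm. The gradient of $\log\mathcal D$ is $-\frac12R^2(I+R)^{-1}$, which is bounded in that norm along the segment between them. So $\mathcal D(R(p^*))\sim\mathcal D(R(p))$.

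*Uniqueness.* The existence of a Bethe point implies that $d_i\le n-2$. So the map $\Phi$ of Lemma 5 is defined on all real arrays. In the notation of that proof, for $k\ne i,j$,
$$-\frac{\partial\Phi_{ij}}{\partial\log r_{ki}}=\frac{a_k\big((e'_{d_i-1})^2-e'_{d_i}e'_{d_i-2}\big)}{e_{d_i}e_{d_i-1}},$$
where primes mean that $a_k$ is omitted. These numbers are positive by Newton's inequalities. They sum to 1 by homogeneity.

Let $h$ be the difference of the logarithms of two Bethe points. Then $-h_{ij}$ is an average of the $h_{ki}$, $k\ne i,j$, with positive weights. Choose $i\ne j$ with $|h_{ij}|$ maximal, and choose a third vertex $k$. We obtain in turn $h_{ki}=-h_{ij}$, $h_{jk}=-h_{ki}$ and $h_{ij}=-h_{jk}$. Hence $h=0$. ∎

The derivative formula also shows that $\Phi$ is nonexpansive in $\ell^\infty$. In a finite-dimensional normed space, averaged iterates of a nonexpansive map that has a fixed point converge to a fixed point [Is]. So the iteration $h\mapsto\frac12(h+\Phi(h))$ converges to $\log r$ from any starting point.

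### Proof of Corollary 2

For $0<a\le1$, at most $\Delta/a$ vertices have $\Delta d_j/M>a$, and their total degree is at most $2J/a$. Taking $a=\sqrt{J/M}$ gives
$$\sum_j\frac{d_j}M\min\Big(1,\frac{\Delta d_j}M\Big)\le3\sqrt{J/M}=o(1).$$

Choose $x$ as in the previous proof, with $\kappa=1$, and let $X=\sum x_j$. By (18),
$$v_{ij}=x_ix_j\big(1+O(\min(1,\Delta d_j/M))\big)\qquad(i\ne j).$$
Hence $V_i\sim x_iX$ uniformly. It follows that $R$ is within $o(1)$, in Hilbert–Schmidt norm, of the rank-one projection with entries $\sqrt{x_ix_j}/X$. Thus $2\mathcal D(R)\to\sqrt2e^{1/4}$.

Under uniform integrability, any $o(n)$ vertices have total degree $o(n)$. This gives first $\Delta=o(n)$, and then $J=o(n)=o(M)$. Power-law sequences with $\tau>2$ are uniformly integrable. ∎

### Proof of Corollary 3

The odds have the form required in Theorem 1, with $x=\pi$ and with $K^2$ in place of $K$. Since $\Delta\le J$, it suffices to show that $J/M\to0$ in probability for the random sequence $D$.

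Let $S=\|\pi\|_1$ and $\mu_i=\mathbb ED_i\le K\pi_iS$. By Chebyshev's inequality, $M\gtrsim S^2$ with probability tending to 1. Also $\mathbb E\sum D_i^2\lesssim S^2(\|\pi\|_2^2+1)$. Summing the bound $\mathbb E(e^{D_i}-1)\le2\mu_ie^{2\mu_i}$ over $i$ gives $\Delta=O_{\mathbb P}(\|\pi\|_\infty S+\log S)$.

By Cauchy–Schwarz, $J^2\le\Delta\sum D_i^2$. Since $\|\pi\|_2^2\le S$,
$$\frac{J^2}{M^2}=O_{\mathbb P}\left(\frac{\|\pi\|_\infty\|\pi\|_2^2+\log S}{S}\right)=o_{\mathbb P}(1).\qquad∎$$
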